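\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\def\lec{\lesssim}
\def\div{\mathop{\rm div}\nolimits}
\def\grad{\mathop{\rm grad}\nolimits}
\def\Ric{\mathop{\rm Ric}\nolimits}
\def\bp{\bar\partial}
\def\tp{\widetilde\partial}
\def\ul{\underline}
\def\TT{\mathcal T}
\def\GG{\mathcal G}
\def\BB{\mathcal B}
\def\CC{\mathcal C}
\def\EE{\mathcal E}
\def\NN{\mathcal N}
\def\RR{\mathcal R}

\begin{document}
\title{On shock fronts for the Einstein-Euler equations\\ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Einstein equations coupled to a perfect fluid which is discontinuous across a free timelike hypersurface. For compatible piecewise smooth data, we prove the local existence and geometric uniqueness of a spacetime containing a shock front. No symmetry, analyticity, or smallness is assumed. The shock is required to satisfy an explicit stability inequality, which holds for Lax shocks of every strength in an ideal gas and in a radiation fluid. The main tool is a wave equation for the pressure, whose Neumann data are second derivatives of the front, estimated with a first order time-space operator tangent to the front.
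\end{abstract}

\section{Introduction}

We study shock waves in a self-gravitating relativistic fluid in $3+1$ dimensions. The pressure, entropy, and velocity jump across a timelike hypersurface, whose position is determined by the Rankine-Hugoniot conditions. The metric is an unknown as well, and its curvature jumps across the same hypersurface. The question is whether data containing a shock have a unique evolution. We answer it for stable shocks with closed fronts of arbitrary shape. To our knowledge, this is the first existence theorem for this Cauchy problem which uses neither symmetry nor analyticity.

Smooth solutions of the Einstein-Euler system were constructed by Choquet-Bruhat~\cite{CB} and Lichnerowicz~\cite{L}, while the jump conditions go back to Taub~\cite{Ta}; see also~\cite{I,L}. Spacetimes with shocks have been obtained in symmetry classes where the equations have one space variable. Smoller and Temple~\cite{ST} matched spherically symmetric metrics across a shock. Weak solutions were constructed in spherical symmetry by Groah and Temple~\cite{GT} and by Burtscher and LeFloch~\cite{BL}, and in plane and Gowdy symmetry in~\cite{BLSS,LR}. For the regularity of the metric when spherical shocks interact, see~\cite{RT}. Without symmetry, Andersson, Oliynyk, and Schmidt~\cite{AO,AOS} treated the jump of the density at the surface of an elastic body, an interface which the matter does not cross.

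In the absence of gravity, multidimensional shock fronts were constructed by Majda~\cite{M1,M2}, using Kreiss symmetrizers, and by Blokhin~\cite{B}, using energy integrals; see also~\cite{Me}. The linear stability of planar shocks in Minkowski space was analyzed in~\cite{K,RA}, and we refer to~\cite{BT} for a survey. The formation of shocks and a restricted form of their development in Minkowski space are due to Christodoulou~\cite{C1,C2}.

Majda's theorem does not apply to the Einstein-Euler system. Gravitational waves pass through the front, and their transmission conditions violate the uniform Lopatinskii condition at glancing frequencies. In addition, the reduced Einstein equations are of second order, so that flattening the front introduces second derivatives of its position, one more than the shock estimates control. Finally, the harmonic gauge has to be propagated through the shock, and harmonic coordinates are in general not piecewise smooth.

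Our approach comes from the work of Kukavica, Ne\v casov\'a, and Tuffaha~\cite{KNT} on a compressible fluid under an elastic plate. They write a second order equation for the density in terms of the material derivative $Q$, and they compute its Neumann data from the motion of the plate. The equation is estimated with $Q$, which is tangential, and the highest order product of Dirichlet and Neumann traces is canceled against a second, suitably weighted, energy identity. Elliptic, vorticity, and div-curl estimates then give the remaining derivatives. At a shock, $Q$ is transversal and there is no plate. However, the tangential part $X$ of $Q$ is timelike for the sound cone behind the shock, and the front satisfies a membrane equation forced by the Neumann trace of the pressure. The weights which produce the cancellation are positive precisely when the waves on this membrane are slower than sound, and this is our stability condition. Applying energy estimates to derivatives of the pressure behind a shock is an idea of Blokhin~\cite{B,BT}, and the stability condition is the relativistic counterpart of Majda's. The new result is the construction and uniqueness of the coupled spacetime.

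The proof has several stages. We first show that there are many compatible data and that they determine the Taylor series of the solution. We then construct piecewise smooth harmonic coordinates and fix the domain. Next, we derive and estimate the hyperbolic problem for the pressure, and we solve the linearized shock problem by deforming it to a potential flow. In the final estimate, the derivatives of the metric with respect to the harmonic coordinates are used as unknowns. They are continuous across the front, so they produce no boundary term and no loss of derivatives. The Rankine-Hugoniot conditions then propagate the gauge.

\section{Model}

The unknowns are a Lorentzian metric $g$, the particle density $n$, the entropy per particle $s$, and a future directed unit vector~$u$. They satisfy
\begin{equation}
 \Ric-\tfrac12Rg+\Lambda g=8\pi\TT,\qquad \div\TT=0,\qquad \div(nu)=0,\qquad \TT=w\,u\otimes u+pg ,
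 \label{EE}
\end{equation}
where $\Lambda\in\mathbb R$. The energy density $\rho=\rho(n,s)$ is a given smooth function on an open set of states, and
\[
 p=n\rho_n-\rho,\qquad w=\rho+p,\qquad \theta=\frac{\rho_s}{n},\qquad c^2=\frac{np_n}{w},\qquad \GG=\frac{p_s}{n\theta}.
\]
Thus $c$ is the sound speed and $\GG$ the Gr\"uneisen coefficient. We assume that $n,w,\theta>0$ and $0<c<1$, and that $(p,s)$ are coordinates on the set of states. Note that
\begin{equation}
 n\theta\,ds=d\rho-w\frac{dn}{n},\qquad dp=\GG\,d\rho+(c^2-\GG)\,w\frac{dn}{n}.
 \label{Gibbs}
\end{equation}
We write $U=(p,s,u)$ and $Q=\nabla_u$. Where $U$ is smooth, the conservation laws are an invertible linear combination of the symmetric hyperbolic system
\begin{equation}
 Qp+wc^2\div u=0,\qquad wQu+\grad p+(Qp)u=0,\qquad Qs=0 .
 \label{Euler}
\end{equation}
In particular, if $N$ is normal to a noncharacteristic hypersurface, then
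\begin{equation}
 U\mapsto\bigl(n\,g(u,N),\TT N\bigr)\quad\text{is a local diffeomorphism.}
 \label{flux}
\end{equation}

Let $\Gamma$ be a timelike hypersurface with the unit normal $N$, pointing from the $-$ side to the $+$ side. A function is \emph{piecewise smooth} if it is $C^\infty$ up to $\Gamma$ from each side, and $[f]=f_+-f_-$ denotes its jump. The Rankine-Hugoniot conditions read
\begin{equation}
 [n\,g(u,N)]=0,\qquad [\TT]N=0\qquad\text{on }\Gamma .
 \label{RH}
\end{equation}
We assume that the fluid crosses $\Gamma$ in the direction of $N$. By \eqref{RH}, the tangential parts of $u_\pm$ are then parallel to the same future unit vector $\tau$, so that
\begin{equation}
 u_\pm=\ell_\pm(\tau+v_\pm N),\qquad \ell_\pm=(1-v_\pm^2)^{-1/2},\qquad
 [n\ell v]=[w\ell^2v]=[w\ell^2v^2+p]=0 .
 \label{RH2}
\end{equation}
We consider compressive Lax shocks,
\begin{equation}
 p_+>p_-,\qquad v_->c_-,\qquad 0<v_+<c_+ ,
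 \label{Lax}
\end{equation}
which satisfy the stability condition
\begin{equation}
 (1+\GG_+)(p_+-p_-)<w_+c_+^2 .
 \label{stab}
\end{equation}
By \eqref{RH2}, the flux $j=n\ell v>0$ is determined by the thermodynamic states through
\begin{equation}
 j^2=-[p]\big/[w/n^2].
 \label{j}
\end{equation}

For the ideal gas $\rho=m_0n+e^sn^\kappa/(\kappa-1)$, where $m_0\geq0$ and $1<\kappa<2$, we have $\GG=\kappa-1$ and $wc^2=\kappa p$. Hence \eqref{stab} reduces to $p_->0$ and always holds. The case $m_0=0$ is the linear law $p=(\kappa-1)\rho$, which includes radiation.

Let $\Sigma$ be a three-manifold and $S\subset\Sigma$ a closed, orientable, two-sided surface. An \emph{initial data set} consists of a $C^1$ Riemannian metric $\bar g$, a continuous symmetric tensor $\bar K$, and a fluid state $U_0$, all piecewise smooth with respect to $S$, which satisfy the Einstein constraint equations on $\Sigma\setminus S$. A \emph{development} is a pair $(g,U)$ on a neighborhood of $\{0\}\times\Sigma$ in $[0,\infty)\times\Sigma$ which induces the data and has the following properties. It is piecewise smooth with respect to $\Gamma=[0,\infty)\times S$, the metric $g$ is $C^1$, the hypersurface $\Gamma$ is timelike, \eqref{EE} holds off $\Gamma$, and \eqref{RH}, \eqref{Lax}, \eqref{stab} hold on~$\Gamma$. Since $g$ is unknown, prescribing $\Gamma$ in this way is only a choice of coordinates. The metric of a development is $C^{1,1}$, and \eqref{EE} holds across $\Gamma$ in the sense of distributions.

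We call a function \emph{flat} if it vanishes to infinite order at $t=0$. A \emph{formal development} is defined in the same way near $S$, except that flat errors are allowed in \eqref{EE} and \eqref{RH}, and \eqref{Lax}--\eqref{stab} are required only on~$S$. The data are \emph{compatible} if they have a formal development. These are the usual corner conditions of all orders. They restrict only the Taylor series of the data along $S$, and they are necessary for the existence of a development.

\begin{Theorem}
\label{T01}
(Existence and uniqueness of shock fronts)
Assume that $(\Sigma,\bar g,\bar K,U_0)$ is a compatible initial data set whose jump across $S$ satisfies \eqref{Lax} and \eqref{stab}.\\
(i) There exists a development of the data.\\
(ii) Any two developments contain neighborhoods of $\Sigma$ related by a piecewise smooth $C^2$ isometry, which is the identity on $\Sigma$ and preserves the front and the fluid variables.
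\end{Theorem}

The theorem concerns a shock which is present initially. We do not treat the emergence of a shock from a smooth solution.

\section{Initial data}

Given coordinates $y^\alpha$, denote $H^\alpha=-\Box_gy^\alpha$, and regard $H$ as a vector field. The \emph{reduced system} consists of \eqref{Euler} and
\begin{equation}
 \Ric_{\alpha\beta}-\nabla_{(\alpha}H_{\beta)}=\Lambda g_{\alpha\beta}+8\pi\bigl(\TT_{\alpha\beta}-\tfrac12g_{\alpha\beta}\,{\rm tr}\,\TT\bigr).
 \label{red}
\end{equation}
The left side equals $-\frac12g^{\mu\nu}\partial_\mu\partial_\nu g_{\alpha\beta}$ plus a smooth function of $(g,\partial g)$.

\begin{Lemma}
\label{L01}
Let $(g,U)$ be a piecewise smooth solution of the reduced system with $g\in C^1$, and assume that \eqref{RH} holds. Then $H\in C^1$, and $\nabla^\alpha\nabla_\alpha H_\beta+\Ric_{\beta\alpha}H^\alpha=0$ on each side of~$\Gamma$.
\end{Lemma}

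\begin{proof}
The equation \eqref{red} may be written as
\begin{equation}
 \bigl(\Ric-\tfrac12Rg+\Lambda g-8\pi\TT\bigr)_{\alpha\beta}=\nabla_{(\alpha}H_{\beta)}-\tfrac12g_{\alpha\beta}\div H ,
 \label{red2}
\end{equation}
and its divergence is the stated wave equation. Since $g\in C^1$, we have $[\partial_\mu\partial_\nu g_{\alpha\beta}]=N_\mu N_\nu b_{\alpha\beta}$ for some $b$. This gives $[R]=b(N,N)-{\rm tr}\,b$ and $[\Ric]N=\frac12[R]N$. Also, $H$ is continuous, and thus $[\nabla_\alpha H_\beta]=N_\alpha\xi_\beta$ for some~$\xi$. Contracting the jump of \eqref{red2} with $N$ and using \eqref{RH}, we get $0=\xi/2$.
\end{proof}

The next statement shows that the solution ahead of the shock and the shape of the front may be chosen freely.

\begin{Proposition}
\label{P01}
Let $(g,U)$ be a smooth solution of \eqref{EE}, and let $\Gamma$ be a timelike hypersurface meeting a spacelike hypersurface $\Sigma$ in a surface $S$ as above. Suppose that $U_+$ is a smooth state on $\Gamma$ which satisfies \eqref{RH}, \eqref{Lax}, and \eqref{stab} with $U_-=U$. Then a neighborhood of $S$ in $\Sigma$ carries compatible data which are induced by $(g,U)$ on the $-$ side and have the trace $U_+$ on the $+$ side.
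\end{Proposition}

\begin{proof}
We use harmonic coordinates for $g$. The hypersurface $\Gamma$ is noncharacteristic for the reduced system at the state $U_+$. Hence the values of $(g,\partial g,U_+)$ on $\Gamma$ determine a formal power series solution in the transversal variable, which we sum on the $+$ side by Borel's lemma. The proof of Lemma~\ref{L01} shows that $H$ and $\nabla H$ vanish on $\Gamma$ and that the wave equation for $H$ holds to infinite order there. Therefore $H$ and the errors in \eqref{EE} vanish to infinite order on~$\Gamma$.

Let $(\bar g,\bar K)$ be the tensors induced on $\Sigma$. The constraints hold to infinite order on $S$. They prescribe $\TT\bar n$ in terms of $(\bar g,\bar K)$, where $\bar n$ is the unit normal to $\Sigma$. By \eqref{flux}, they can be solved exactly near $S$ through a change of the fluid state which vanishes to infinite order on~$S$. Keeping the lapse and the shift, we now compute the Taylor series in $t$ from the corrected data, and we sum it. This does not alter the Taylor series along $S$. Thus the errors in \eqref{RH} and the jumps of $g$ and $\partial g$ are flat, and a flat correction removes these jumps.
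\end{proof}

In this proof, we may add to $(\bar g,\bar K)$ on the $+$ side arbitrary tensors vanishing to infinite order on $S$, so the data need not be piecewise analytic. For the linear law, \eqref{RH2} gives $v_+=c^2/v_-$, and the state $U_+$ exists whenever $v_->c$. For instance, any closed surface expanding supersonically into a radiation filled Friedmann universe produces data to which Theorem~\ref{T01} applies.

\begin{Lemma}
\label{L02}
Let $(g,U)$ and $(g',U')$ be two developments of the same data. Near $S$, there is a piecewise smooth $C^2$ diffeomorphism $\Psi$, equal to the identity on $\Sigma$ and preserving $\Gamma$, such that $\Psi^*(g',U')-(g,U)$ is flat.
\end{Lemma}

\begin{proof}
Extend each side of each development smoothly, and use on it the Gaussian coordinates based on $\Sigma$. In these coordinates, \eqref{EE} and the data determine all derivatives of the solution on $\Sigma$. Parametrize the front by its intrinsic unit speed geodesics orthogonal to $S$, and let $x_\pm(t,\cdot)$ be this parametrization in the coordinates of the two sides. The vectors $\partial_tx_\pm$ and $N$ form an oriented orthonormal basis of the plane normal to the surface $x_\pm(t,S)$. Such a basis is determined uniquely and smoothly by the number $g(u_\pm,N)=j/n_\pm$. By \eqref{j}, this number is a smooth function of $(x_+,x_-)$. Thus $x=(x_+,x_-)$ solves a system $\partial_tx=\mathcal F(x,\nabla_Sx)$. The Taylor series of $\mathcal F$ at the initial values is the same for both developments, and hence $x'-x$ is flat.

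Let $\Psi_\pm$ be the identity in the Gaussian coordinates, corrected by a flat term so that $\Psi_\pm\circ x_\pm=x'_\pm$. These maps agree on $\Gamma$, and they are isometries up to flat errors. The first and second derivatives of an isometry along $\Gamma$ are determined by its restriction to $\Gamma$, the unit normals, and the Christoffel symbols, all of which are continuous. Therefore the jumps of $\partial\Psi$ and $\partial^2\Psi$ are flat. A flat correction vanishing on $\Gamma$ removes them.
\end{proof}

\section{Preliminary estimates}

We work near $S$, with a coordinate $r$ such that $\Gamma=\{r=0\}$, and set
\[
 \Omega^\pm=[0,T]\times S\times\{0\leq\pm r\leq r_0\},\qquad \Omega=\Omega^-\cup\Omega^+,\qquad \Gamma=[0,T]\times S .
\]
Given a formal development, we choose $\partial_t$ timelike and tangent to $\Gamma$. If $r_0$ and $T$ are small, then the level sets of $t$ are spacelike and those of $r$ are timelike. Also, the fluid crosses the latter in the direction of increasing $r$, supersonically in $\Omega^-$ and subsonically in $\Omega^+$. These properties persist under small perturbations.

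Fix a cut-off function $\chi(r)$ supported in $|r|<r_0/2$ and equal to $1$ for $|r|\leq r_0/4$. Let
$\CC=\{|r|\leq r_0/2+C_*t\}$, where $C_*$ exceeds the coordinate speed of light, and assume that $C_*T\leq r_0/8$. A function on $\Omega$ is \emph{admissible} if it is piecewise smooth, flat, and supported in $\CC$. A function on $\Gamma$ is admissible if it is smooth and flat.

By $\bp$ we denote $\partial_t$ together with a fixed finite family of vector fields spanning $TS$, and we write $\partial=(\bp,\partial_r)$. For $\gamma\geq1$, let
\[
 \Vert f\Vert_m^2=\sum_\pm\sum_{|I|\leq m}\Vert e^{-\gamma t}\partial^If\Vert^2_{L^2(\Omega^\pm)},
 \qquad
 |f|_m^2=\sum_{|I|\leq m}\Vert e^{-\gamma t}\bp^If\Vert^2_{L^2(\Gamma)} .
\]
We use the same symbol for functions defined on one side only. The constants in the estimates do not depend on $\gamma$ or~$T$. For admissible functions, integration in $t$ and in $r$ gives
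\begin{equation}
 \gamma\Vert f\Vert_{m-1}\leq\Vert f\Vert_m,\qquad \gamma|f|_{m-1}\leq|f|_m,\qquad
 \sum_{|I|\leq m-1}|\partial^If_\pm|_0\lec\gamma^{-1/2}\Vert f\Vert_m .
 \label{low}
\end{equation}
If $X$ is a vector field on $\Omega^+$ with $Xt>0$, then for large $\gamma$ we have the transport estimate
\begin{equation}
 \gamma\Vert f\Vert_m^2\lec\gamma^{-1}\Vert Xf\Vert_m^2+\sum_{|I|\leq m}|\partial^If|_0^2 ,
 \label{transp}
\end{equation}
obtained by testing $X\partial^If$ with $e^{-2\gamma t}\partial^If$.

\begin{Lemma}
\label{L03}
Let $X$ be a vector field with $Xt>0$, and let $\mathcal P$ be a scalar second order operator whose principal symbol is positive on the nonzero covectors annihilating~$X$. Let $f$ be admissible.\\
(i) On $\Omega^+$, we have
$\gamma\Vert f\Vert_2^2\lec\gamma\Vert Xf\Vert_1^2+\gamma\Vert\mathcal Pf\Vert_0^2+\gamma^{-1}\Vert f\Vert_2^2+|f|_2^2$.\\
(ii) On $\Gamma$, we have $|f|_{m+2}\lec|Xf|_{m+1}+|\mathcal Pf|_m+|f|_{m+1}$, for $m=0,1$.
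\end{Lemma}

\begin{proof}
Expressing $\partial_t$ through $X$ and spatial derivatives, we write $\mathcal Pf$ as an elliptic operator on the time slices applied to $f$, plus first derivatives of $Xf$ and lower order terms. For (i), we apply the $H^2$ estimate for the Dirichlet problem on each slice and integrate in time. The squared $H^{3/2}$ norm of the boundary data contributes at most $C\gamma|f|_1|f|_2\lec|f|_2^2$. For (ii), we use the elliptic estimate on~$S$. In both cases, the derivatives involving $\partial_t$ are recovered from $Xf$.
\end{proof}

The next statement is a linear transmission result of the type used in~\cite{AO}.

\begin{Lemma}
\label{L04}
Let $g$ be a continuous, piecewise smooth metric on $\Omega$ with the causal properties above, and let $b^\mu$ be piecewise smooth. For every admissible $f$, the equation
$g^{\mu\nu}\partial_\mu\partial_\nu h+b^\mu\partial_\mu h=f$ has a unique admissible solution $h\in C^1(\Omega)$.
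\end{Lemma}

\begin{proof}
All time derivatives of $g^{\mu\nu}$ are Lipschitz, those of $b^\mu$ are bounded, $g^{00}<0$, and $(g^{ij})$ is positive definite since $\partial_t$ is timelike. We write the spatial part in divergence form and impose $h=0$ at $r=\pm r_0$. The Galerkin method, with the energy estimates for the equations differentiated in $t$, gives a unique solution which vanishes for $t<0$ and satisfies $\partial_t^jh\in L^\infty_tH^1$ for all~$j$. By finite speed of propagation, it is supported in~$\CC$. Now $\partial_i(g^{ij}\partial_jh)$ is a combination of $f$, $\partial\partial_th$, and $\partial h$. Thus $\partial_t^jh\in L^\infty_tH^2$ across $\Gamma$ for all $j$. If all $\partial_t^jh$ are piecewise $H^m$, then the regularity theorem for elliptic transmission problems shows that they are piecewise $H^{m+1}$. Hence $h$ is piecewise smooth, and it is $C^1$ since it belongs to~$H^2$.
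\end{proof}

\section{The equations on a fixed domain}
\label{sec5}

\subsection{Harmonic coordinates and the ALE variables}

Since $S$ is closed and orientable, its collar embeds in $\mathbb R^3$. Together with $t$, this provides global coordinates $x^\alpha$ on~$\Omega$.

\begin{Lemma}
\label{L05}
Let $g$ be the metric of a formal development. Near $S$, there are piecewise smooth $C^2$ coordinates $y^\alpha$ with $\Box_gy=0$ such that $y=x$ and $dy=dx$ on~$S$. If $g'$ is another piecewise smooth $C^1$ metric and $g'-g$ is flat, then there are such coordinates $y'$ for $g'$ with $y'-y$ flat.
\end{Lemma}

\begin{proof}
We use three formal series, each summed by Borel's lemma. Let $y_-$ have the Cauchy data of $x$ at $t=0$, with $\Box_gy_-$ flat on $\Omega^-$. Let $\hat y$ agree with $y_-$ to first order on $\Gamma$, with $\Box_g\hat y$ vanishing to infinite order on $\Gamma$ from the $+$ side. Finally, let $y_+$ have the Cauchy data of $\hat y$ at $t=0$, with $\Box_gy_+$ flat on $\Omega^+$. Then $y_+$ and $\hat y$ have the same Taylor series along $S$, so $[y]$ and $[\partial_ry]$ are flat. Subtracting $[y]+r[\partial_ry]$ from $y_+$, we get a $C^1$ map for which $\Box_gy$ is flat. We add to it the solution of $\Box_gh=-\chi\Box_gy$ from Lemma~\ref{L04}. The result is harmonic near $S$. Since the Christoffel symbols are continuous, the equation gives $[\partial_r^2y]=0$. For the last assertion, solve $\Box_{g'}h=-\chi\Box_{g'}y$ and set $y'=y+h$.
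\end{proof}

Fix a formal development $(g_*,U_*)$. By \eqref{flux}, we may change $U_*$ on $\Omega^+$ by a flat function so that \eqref{RH} holds exactly. Let $y_*$ be given by Lemma~\ref{L05}, and reduce $r_0$ and $T$ so that these are harmonic coordinates on all of $\Omega$. From now on, $g$ stands for the ten components of the metric in the harmonic coordinates, and $u$ is represented by its three covariant spatial components. Let $N_*\colon\Gamma\to\mathbb R^4$ be the components of the unit normal for $g_*$. For a function $\phi$ on $\Gamma$, we define the ALE map and the corresponding derivatives by
\[
 \eta=y_*+\chi(r)\phi N_*,\qquad \tp_\alpha=\bigl((\partial\eta)^{-1}\bigr)^\mu_\alpha\,\partial_{x^\mu} .
\]
The front is $\eta(\Gamma)$, the map $\eta$ is $C^2$, and $\tp_\alpha$ represents $\partial/\partial y^\alpha$.

With $P=\tp g$ and $W=(U,g,P)$, we solve
\begin{align}
 g^{\alpha\beta}\tp_\alpha\tp_\beta g&=B_1(W)+(1-\chi)R_1 &&\text{in }\Omega^\pm,\qquad g\in C^1(\Omega),\label{S1}\\
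 LU:=A^\alpha(U,g)\tp_\alpha U&=B_2(W)+(1-\chi)R_2 &&\text{in }\Omega^\pm,\label{S2}\\
 \mathcal H(U_\pm,g,\phi,\bp\phi)&=0&&\text{on }\Gamma .\label{S3}
\end{align}
Without $R_1$ and $R_2$, these are \eqref{red}, \eqref{Euler}, and \eqref{RH}. The functions $R_1$ and $R_2$ are the flat errors which $W_*$ and $\phi=0$ leave in the first two of these equations. Thus \eqref{S1}--\eqref{S2} is the reduced system for $|r|\leq r_0/4$. We denote
\[
 \dot W=W-W_*,\qquad Y=(\dot W,\phi),\qquad Z=\bigl(\dot W,\chi\phi,\partial(\chi\phi)\bigr),\qquad \RR_m=\Vert\chi(R_1,R_2)\Vert_m ,
\]
and we seek an admissible $Y$ with $\dot g$ and $\dot P$ continuous. The $C^m$ norms below are taken on each side separately.

\subsection{The linearized jump conditions}

On each level set of $r$ in $\Omega^+$, we write $u=\ell(\tau+vN)$, where $N$ is the unit normal and $\tau$ is a unit tangent vector. Set $\hat N=\ell(v\tau+N)$, so that $\hat N\perp u$ and
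\begin{equation}
 \tau=\ell(u-v\hat N),\qquad N=\ell(\hat N-vu).
 \label{boost}
\end{equation}
Let $D$ be the gradient projected on the plane orthogonal to $\tau$ and $N$. Let $\Delta_\perp$ be a second order tangential operator with the principal symbol of $D\cdot D$. A variation $\dot U$ is described by $\pi=\dot p/w$, $\dot s$, and the velocity variation $V\perp u$, which we split as $V=z\hat N+V_\perp$. For functions $k=(k_1,\dots,k_4)$ on $\Gamma$, we introduce the boundary operator
\[
 \BB_k(\dot U_+,\phi)=\bigl(\pi+k_1\tau\phi,\ z-k_2\tau\phi,\ V_\perp-k_3D\phi,\ \dot s-k_4\tau\phi\bigr)
\]
and the convex conditions
\begin{equation}
 k_1>0,\qquad k_3>0,\qquad \ell(c^2-v^2)k_2>vk_3 .
 \label{kcond}
\end{equation}
Here and below, the quantities without a sign are taken on the $+$ side.

\begin{Lemma}
\label{L06}
After multiplying $\mathcal H$ by an invertible matrix function on $\Gamma$, its linearization $\BB_*$ with respect to $(U_\pm,\phi)$ at $Y=0$ equals $\BB_k$ plus terms of order zero in $(\dot U_-,\phi)$, and $k$ satisfies \eqref{kcond}.
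\end{Lemma}

\begin{proof}
Let $\sigma=1-v/v_-$, $\mu=[p]/w$, and $E=[\TT(\tau,\tau)]/w$. From \eqref{RH2}, we obtain
\begin{equation}
 \mu=\ell^2v(v_--v),\qquad [n\ell]=n\ell\sigma,\qquad E=\ell^2\sigma(1-vv_-)=\sigma(1-\mu).
 \label{alg}
\end{equation}
By \eqref{Lax}, the numbers $\mu$, $\sigma$, and $E$ are positive. We omit the terms of order zero in $(\dot U_-,\phi)$. The variation of the normal is then $(\tau\phi)\tau-D\phi$. Since $[\TT]N=0$, we have $[\TT]\tau=-wE\tau$, and the linearization of \eqref{RH} reads
\[
 \ell v\dot n+n\ell z=n\ell\sigma\,\tau\phi,\qquad
 \ell v(\dot wu+wV)+w\ell z\,u+\dot pN=wE(\tau\phi)\tau+w\mu D\phi .
\]
Using \eqref{boost}, we get $V_\perp=\ell v_-\sigma D\phi$ and
\[
 v\dot n/n+z=\sigma\,\tau\phi,\qquad v\dot\rho/w+z=E\,\tau\phi,\qquad \pi+vz=-vE\,\tau\phi .
\]
By \eqref{Gibbs}, the first two equations determine $\dot s$ as a multiple of $\tau\phi$ and give $v\pi+c^2z=\sigma(c^2-\GG\mu)\tau\phi$. Since $0<v<c$, the system is uniquely solvable for $\dot U_+$, with
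\[
 k_2=\frac{\sigma\bigl(c^2+v^2-(\GG+v^2)\mu\bigr)}{c^2-v^2},\qquad k_1=v(k_2+E),\qquad k_3=\ell v_-\sigma .
\]
Since $vv_-=v^2+\mu(1-v^2)$ by \eqref{alg}, we arrive at
\[
 \ell(c^2-v^2)k_2-vk_3=\ell\sigma\bigl(c^2-(1+\GG)\mu\bigr),
\]
which is positive exactly when \eqref{stab} holds. Then also $k_2>0$ and $k_1>0$.
\end{proof}

\section{A hyperbolic problem for the pressure}
\label{sec6}

In this and the next section, the coefficients of $L$ and all the vector fields are computed from a given $Y$ with $\Vert Z\Vert_{C^5}\leq\delta$, and $(\dot U,\phi)$ denotes the unknown of the linear problem
\begin{equation}
 L\dot U=F\quad\text{in }\Omega^\pm,\qquad \BB(\dot U,\phi)=G\quad\text{on }\Gamma .
 \label{lin}
\end{equation}
We allow $L$ to contain an additional term of order zero, and we assume that $\BB=\BB_k+\BB'+\BB''$. Here $k$ satisfies \eqref{kcond}, the term $\BB'$ is linear in $(\dot U_+,\bp\phi)$ with coefficients of size $O(\delta)$ in $C^2$, and $\BB''$ is of order zero in $(\dot U_-,\phi)$. By Lemma~\ref{L06}, the fixed operator $\BB_*$ has this form for small $\delta$, with $\BB'$ accounting for the change of the vector fields. The constants below are uniform as long as $k$ and the coefficients of order zero are bounded in $C^3$ and \eqref{kcond} holds with a fixed margin.

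\begin{Theorem}
\label{T02}
If $\delta$ is sufficiently small and $\gamma$ sufficiently large, then every admissible solution of \eqref{lin} satisfies
\begin{equation}
 \gamma\Vert\dot U\Vert_2^2+|\dot U_\pm|_2^2+|\phi|_3^2\lec\gamma^{-1}\Vert F\Vert_2^2+|G|_2^2 .
 \label{main}
\end{equation}
\end{Theorem}

The proof occupies the rest of this section. Let $e_1,e_2,e_3$ be an orthonormal frame of $u^\perp$, obtained by projecting and orthonormalizing the spatial coordinate vectors, and let $V_i=g(V,e_i)$. The interior equations read
\begin{equation}
 c^{-2}Q\pi+e_iV_i=f_0,\qquad QV_i+e_i\pi=f_i,\qquad Q\dot s=f_4 ,
 \label{frame}
\end{equation}
where $f$ is a combination of $F$ and $\dot U$. This system is symmetric, and its symbol at a covector $\xi$ is positive definite when $\xi(u)>c(\sum_i\xi(e_i)^2)^{1/2}$. This is the case for $\xi=dt$ and, in $\Omega^-$, for $\xi=dr$. Hence no boundary condition is needed in $\Omega^-$, and the energy estimates for the derivatives of order at most two give
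\begin{equation}
 \gamma\Vert\dot U|_{\Omega^-}\Vert_2^2+|\dot U_-|_2^2\lec\gamma^{-1}\Vert F\Vert_2^2 .
 \label{up}
\end{equation}
We now work in $\Omega^+$ and denote
\[
 \EE=\gamma^{-1/2}\bigl(\Vert F\Vert_2+\Vert\dot U\Vert_2\bigr)+|G|_2+|\phi|_2+\delta\bigl(|\dot U_+|_2+|\phi|_3\bigr).
\]
For functions on $\Gamma$, we write $A\approx_mB$ if $|A-B|_m\lec\EE$. By \eqref{low}, the traces of $F$, $\dot U$, and all their first derivatives are $\approx_00$.

\subsection{The wave equation and its Neumann data}

Let $\Box$ be the wave operator of the acoustic metric $\mathfrak g$, defined by $\mathfrak g^{-1}=-c^{-2}u\otimes u+e_i\otimes e_i$. Its principal part is $-c^{-2}Q^2+e_ie_i$. Eliminating $V$ from \eqref{frame}, we see that $\Box\pi$ is a combination of $F$, $\dot U$, and their first derivatives. Therefore,
\begin{equation}
 \gamma^{-1}\Vert\Box\pi\Vert_1^2\lec\EE^2,\qquad \Box\pi\approx_00 .
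 \label{wave}
\end{equation}
With $\lambda=\ell(1-v^2/c^2)^{1/2}$, introduce the first order operators
\[
 X=\frac{1}{c\lambda}\,\tau,\qquad \nu=\frac{\ell}{\lambda}\Bigl(\hat N-\frac{v}{c^2}\,u\Bigr).
\]
The operator $X$ is a multiple of the tangential part of $Q$, while $g(\nu,N)=\lambda>0$. By \eqref{boost},
\[
 -X\otimes X+\nu\otimes\nu=-c^{-2}u\otimes u+\hat N\otimes\hat N .
\]
Thus, for the metric $\mathfrak g$, the vector $X$ is unit timelike, $\nu$ is the inward unit normal, and $\Box=-X^2+\nu^2+\Delta_\perp$ up to first order terms.

To compute $\nu\pi$, we use the first equation in \eqref{frame} and the $\hat N$ component of the second,
\[
 c^{-2}Q\pi+\hat Nz+D\cdot V_\perp\approx_10,\qquad Qz+\hat N\pi\approx_10 .
\]
We multiply the first by $-\ell v$ and the second by $\ell$, and add. By \eqref{boost}, this gives
$\lambda\nu\pi\approx_1-\tau z+\ell v\,D\cdot V_\perp$.
On the other hand, $\BB_k(\dot U_+,\phi)\approx_20$ by \eqref{up}. We obtain
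\begin{equation}
 \pi\approx_2-a_0X\phi,\qquad a_1X^2\phi-a_2\Delta_\perp\phi\approx_1-\nu\pi ,
 \label{membrane}
\end{equation}
where $a_0=c\lambda k_1$, $a_1=c^2\lambda k_2$, and $a_2=\ell vk_3/\lambda$. The second relation is the membrane equation for the front. The conditions \eqref{kcond} are equivalent to
\begin{equation}
 a_0>0,\qquad a_1>a_2>0 .
 \label{acond}
\end{equation}

\subsection{Cancellation of the boundary term}

Let $q=(q_1,q_2)=(X\pi,\nu\pi)$. By \eqref{wave}, we have $\gamma^{-1}\Vert\Box q\Vert_0^2\lec\EE^2$. Applying $a_0X$ to the membrane equation, and then using the first relation in \eqref{membrane} and $\Box\pi\approx_00$, we get
\[
 a_0Xq_2\approx_0a_1X^2\pi-a_2\Delta_\perp\pi\approx_0(a_1-a_2)Xq_1+a_2\nu q_2 .
\]
Also, $\nu q_1\approx_0Xq_2$. Hence $q$ satisfies the Neumann condition
\begin{equation}
 \nu q\approx_0\mathsf A\,Xq,\qquad
 \mathsf A=\begin{pmatrix}0&1\\-b_1&b_2\end{pmatrix},\qquad b_1=\frac{a_1-a_2}{a_2},\qquad b_2=\frac{a_0}{a_2},
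 \label{Neu}
\end{equation}
with $b_1,b_2>0$ by \eqref{acond}. The energy identity for $q_1$ contains the boundary term $Xq_1\,\nu q_1$, whose leading part $Xq_1Xq_2$ has no sign. After multiplication by $b_1$, it cancels with a term in the energy identity for $q_2$. To control $Xq_1$ as well, we add a small cross term and use the weight
\[
 \mathsf K=\begin{pmatrix}b_1&-\epsilon\\-\epsilon&1\end{pmatrix},\qquad\text{for which}\qquad
 \xi\cdot\mathsf K\mathsf A\xi=\epsilon b_1\xi_1^2-\epsilon b_2\xi_1\xi_2+(b_2-\epsilon)\xi_2^2 .
\]
We fix $\epsilon>0$ so that this form and $\mathsf K$ are positive definite, and we extend $\mathsf K$ independently of~$r$.

Consider the tensor
$\mathsf T_{\alpha\beta}=\partial_\alpha q\cdot\mathsf K\partial_\beta q-\frac12\mathfrak g_{\alpha\beta}\,\mathfrak g^{\alpha'\beta'}\partial_{\alpha'}q\cdot\mathsf K\partial_{\beta'}q$.
Its divergence is $\Box q\cdot\mathsf K\partial_\beta q+O(|\partial q|^2)$. Denote
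\[
 \mathcal I=\gamma\Vert q\Vert_1^2+e^{-2\gamma T}\Vert\partial q(T)\Vert_{L^2}^2 .
\]
The time slices are spacelike for $\mathfrak g$, and $X$ is timelike and tangent to $\Gamma$. Integrating the divergence of $e^{-2\gamma t}\mathsf T(X,\cdot)$, we thus get, for large $\gamma$,
\[
 \frac1C\,\mathcal I+\int_\Gamma e^{-2\gamma t}Xq\cdot\mathsf K\nu q\leq C\gamma^{-1}\Vert\Box q\Vert_0^2 ,
\]
with the surface measure of $\mathfrak g$. By \eqref{Neu} and Young's inequality, $\mathcal I+|Xq|_0^2+|\nu q|_0^2\lec\EE^2$. The same identity with $\nu$ in place of $X$ yields
\[
 \Bigl|\int_\Gamma e^{-2\gamma t}\bigl(\nu q\cdot\mathsf K\nu q+Xq\cdot\mathsf KXq-Dq\cdot\mathsf KDq\bigr)\Bigr|\lec\mathcal I+\gamma^{-1}\Vert\Box q\Vert_0^2 ,
\]
which bounds $|Dq|_0$. In summary,
\begin{equation}
 \gamma\Vert q\Vert_1^2+|q|_1^2+|\nu q|_0^2\lec\EE^2 .
 \label{qest}
\end{equation}

\subsection{Full regularity of the front and the pressure}

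By \eqref{wave} and \eqref{qest}, we have $\Delta_\perp\pi\approx_0Xq_1-\nu q_2\approx_00$. Lemma~\ref{L03}~(ii) with $\mathcal P=\Delta_\perp$ gives $|\pi|_2\lec\EE$. Then \eqref{membrane} and \eqref{qest} imply $|X\phi|_2+|\Delta_\perp\phi|_1\lec\EE$, and the same lemma gives $|\phi|_3\lec\EE$. The boundary condition now bounds $|\dot U_+|_2$. Since $\Gamma$ is noncharacteristic, the equation expresses $\partial_r\dot U$ in terms of $\bp\dot U$, $\dot U$, and~$F$. Thus
\begin{equation}
 |\phi|_3+\sum_{|I|\leq2}|\partial^I\dot U_+|_0\lec\EE .
 \label{traces}
\end{equation}
Finally, Lemma~\ref{L03}~(i) with $\mathcal P=\Box$, together with \eqref{low}, \eqref{wave}, \eqref{qest}, and \eqref{traces}, leads to
\begin{equation}
 \gamma\Vert\pi\Vert_2^2\lec\EE^2 .
 \label{pest}
\end{equation}

\subsection{Vorticity and div-curl estimates}

Let $\omega_{ij}=e_iV_j-e_jV_i$. By \eqref{frame}, $Q\omega$ is a combination of $F$, $\dot U$, and their first derivatives. Therefore, \eqref{transp} and \eqref{traces} give
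\[
 \gamma\Vert\omega\Vert_1^2+\gamma\Vert\dot s\Vert_2^2\lec\EE^2 .
\]
From \eqref{frame} and \eqref{pest}, we also have $\gamma\Vert QV_i\Vert_1^2+\gamma\Vert e_jV_j\Vert_1^2\lec\EE^2$. Up to first order terms,
$e_je_jV_i=e_j\omega_{ji}+e_i(e_jV_j)$.
Applying Lemma~\ref{L03}~(i) with the vector field $Q$ and $\mathcal P=e_je_j$, we obtain $\gamma\Vert V\Vert_2^2\lec\EE^2$.

We have shown that the left side of \eqref{main} is bounded by $C\EE^2$. The terms in $\EE$ which contain $\dot U$ or $\phi$ are absorbed if $\delta$ is small and $\gamma$ is large. This proves Theorem~\ref{T02}.\qed

\section{Solvability of the linear problem}

\begin{Lemma}
\label{L07}
If $\delta$ is sufficiently small, then \eqref{lin} has a unique admissible solution for all admissible $F$ and~$G$.
\end{Lemma}

\begin{proof}
Applying \eqref{main} to $\bp^I(\dot U,\phi)$ with $|I|\leq m-2$, and recovering the normal derivatives from the equation, we get
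\begin{equation}
 \gamma\Vert\dot U\Vert_m^2+|\dot U_\pm|_m^2+|\phi|_{m+1}^2\leq C_m\bigl(\gamma^{-1}\Vert F\Vert_m^2+|G|_m^2\bigr)
 \label{high}
\end{equation}
for $m\geq2$ and large $\gamma$, since the commutators are absorbed by \eqref{low}. Here $C_m$ and $\gamma$ may depend on higher norms of the coefficients.

We first solve one particular problem $(L^0,\BB^0)$ of our class. In $\Omega^-$, we keep $L$ and restrict the solution of an extended symmetric hyperbolic Cauchy problem. In $\Omega^+$, define a one-form $\vartheta$ by $\vartheta(u)=-\pi$ and $\vartheta(e_i)=V_i$, and consider
\begin{align*}
 &\div_{\mathfrak g}\vartheta=F_0,\qquad d\vartheta(u,e_i)=F_i,\qquad Q\dot s=F_4&&\text{in }\Omega^+,\\
 &\vartheta|_{T\Gamma}-d\phi=G_1,\qquad \vartheta(\nu)-X\phi=G_2,\qquad \dot s=G_3&&\text{on }\Gamma .
\end{align*}
The interior equations have the form \eqref{frame}. Since $\vartheta(\tau)=-\ell(\pi+vz)$ and $\lambda\vartheta(\nu)=\ell(z+v\pi/c^2)$, the boundary operator is an invertible multiple of $\BB^0=\BB_{k^0}$, where
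\[
 k^0=\Bigl(\frac{c}{\ell(c-v)},\ \frac{1}{\ell(c-v)},\ 1,\ 0\Bigr)
\]
satisfies \eqref{kcond}. Subtracting an admissible extension of the boundary data, we may assume that $G=0$. We find $\dot s$ by integrating along the flow lines, which enter $\Omega^+$ through $\Gamma$. In the same way, we find a one-form $\vartheta_1$, vanishing on $\Gamma$ and at $t=0$, whose Lie derivative along $u$ takes the values $0$ on $u$ and $F_i$ on $e_i$. Then $\vartheta_1(u)=0$ and $d\vartheta_1(u,e_i)=F_i$. It remains to set $\vartheta=\vartheta_1+d\Phi$ and $\phi=\Phi|_\Gamma$, where
\[
 \Box\Phi=F_0-\div_{\mathfrak g}\vartheta_1\quad\text{in }\Omega^+,\qquad \nu\Phi=X\Phi\quad\text{on }\Gamma .
\]
This is a wave equation with smooth coefficients and the absorbing condition on a timelike boundary. For a smooth flat source, it has a smooth flat solution, which obeys finite speed of propagation~\cite{Ik,KRSW}. Thus $(L^0,\BB^0)$ is solvable in the admissible class.

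Let $\mathbb X_m$ be the completion of the admissible pairs in the norm $\Vert\dot U\Vert_m+\Vert L\dot U\Vert_m+|\dot U_\pm|_m+|\phi|_{m+1}$, and let $\mathbb Y_m$ be the completion of the admissible data in the norm $\Vert F\Vert_m+|G|_m$. Since $L-L^0$ is of order zero, the operators on the segment from $(L^0,\BB^0)$ to $(L,\BB)$ are bounded from $\mathbb X_m$ to $\mathbb Y_m$. Since \eqref{kcond} is convex, they satisfy \eqref{high} uniformly. The first one has closed and dense range, so it is invertible. By the method of continuity, $(L,\BB)$ is invertible. The solutions for different $m$ agree by the uniqueness in $\mathbb X_2$, and hence the solution is admissible.
\end{proof}

\section{Final estimate}

We now solve \eqref{S1}--\eqref{S3} by iteration. Let $\ul Y$ be admissible, with $\ul g$ and $\ul P$ continuous and $\Vert\ul Z\Vert_{C^5}\leq\delta$. In the next three equations and in the proof of Lemma~\ref{L08}, the operators $\tp$ and $L$ are computed from $\ul Y$. We define $Y$ by
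\begin{align}
 \ul g^{\alpha\beta}\tp_\alpha\tp_\beta g&=B_1(\ul W)+(1-\chi)R_1,\qquad g\in C^1(\Omega),\qquad P=\tp g,\label{I1}\\
 L\dot U&=F:=B_2(\ul W)+(1-\chi)R_2-LU_*,\label{I2}\\
 \BB_*(\dot U,\phi)&=G:=\BB_*(\ul{\dot U},\ul\phi)-\mathcal H(\ul U_\pm,\ul g,\ul\phi,\bp\ul\phi).\label{I3}
\end{align}
The sources in the equations for $\dot g$ and $(\dot U,\phi)$ are admissible. By Lemmas~\ref{L04} and~\ref{L07}, there is a unique admissible $Y$, and $g$ and $P$ are continuous. The fixed points are the solutions of \eqref{S1}--\eqref{S3}. We use the norms
\[
 \mathcal S_m(Y)^2=\sum_{|I|\leq m-2}\bigl(|\bp^I\dot U_\pm|_2^2+|\bp^I\phi|_3^2\bigr),\qquad
 \NN_m(Y)^2=\Vert\dot W\Vert_m^2+\gamma^{1/2}|\dot g|_m^2+\mathcal S_m(Y)^2 ,
\]
noting that $\Vert Z\Vert_m\leq C_m\NN_m(Y)$.

\begin{Lemma}
\label{L08}
There is $\delta\in(0,1/2]$ with the following property. Let $m\geq10$, and assume that $\Vert\ul Z\Vert_{C^5}\leq\delta$ and that $Z$ and $\ul Z$ are bounded by $M$ in $C^{\lfloor(m+1)/2\rfloor}$. Then
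\begin{equation}
 \NN_m(Y)\leq\tfrac12\bigl(\NN_m(\ul Y)+\RR_m\bigr),\qquad \gamma\geq\gamma_m ,
 \label{final}
\end{equation}
where $\gamma_m$ depends on $m$ and $M$, but not on~$T$.
\end{Lemma}

\begin{proof}
Denote $\mathcal A=\NN_m(\ul Y)+\RR_m$, and let $C_m$ depend on $m$ and $M$. Every term produced below by the chain and product rules contains at most $m+1$ derivatives of $(Z,\ul Z)$, with at most $m$ on a single factor. We estimate the highest factor in the weighted $L^2$ norm and the others by~$M$.

We start with the metric. The second order equation for $\dot g$ contains $\bp^2\ul\phi$, which is not controlled in $H^m$. Instead, we use the fact that the operators $\tp_\alpha$ commute. For each component of the metric, \eqref{I1} implies
\begin{equation}
 \tp_\alpha\dot P_\beta-\tp_\beta\dot P_\alpha=f_{\alpha\beta},\qquad \ul g^{\alpha\beta}\tp_\alpha\dot P_\beta=f_0,\qquad [\dot P]=0 .
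 \label{Psys}
\end{equation}
The sources, which contain $\tp P_*$, are smooth functions of the point and of $\ul Z$. They reduce to $0$ and $-\chi R_1$ when $\ul Z=0$. Hence $\Vert f\Vert_m\leq C_m\mathcal A$.

The divergence of $\dot P_\alpha\dot P_\beta-\frac12\ul g_{\alpha\beta}\,\ul g^{-1}(\dot P,\dot P)$ is $O(|f||\dot P|+|\dot P|^2)$. We contract this tensor with $e^{-2\gamma t}\partial_t\ul\eta$ and integrate. The resulting current is continuous across $\Gamma$, so there is no boundary term, and $\gamma\Vert\dot P\Vert_0\lec\Vert f\Vert_0$. The same estimate applies to $\bp^I\dot P$ with $|I|\leq m$, since tangential derivatives preserve continuity. The commutators are bounded by $C_m(\Vert\dot P\Vert_m+\mathcal A)$. Next, the symbol of \eqref{Psys} is injective at every covector which is not null. Thus \eqref{Psys} expresses $\partial_r\dot P$ in terms of $\bp\dot P$ and $f$. By induction on the number of normal derivatives and \eqref{low}, we obtain $\gamma\Vert\dot P\Vert_m\leq C_m\mathcal A$ for large $\gamma$. Finally,
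\[
 \partial\dot g=\partial\ul\eta^\alpha\,\dot P_\alpha+\partial(\chi\ul\phi N_*^\alpha)\,P_{*\alpha} ,
\]
which gives $\Vert\dot g\Vert_{m+1}\leq C_m\mathcal A$. Using \eqref{low}, we conclude that
\begin{equation}
 \Vert(\dot g,\dot P)\Vert_m^2+\gamma^{1/2}|\dot g|_m^2\leq C_m\gamma^{-1/2}\mathcal A^2 .
 \label{gest}
\end{equation}

For the fluid, we have $\Vert F\Vert_m\leq C_m\mathcal A$ in the same way. The function $G$ depends smoothly on $(\ul{\dot U}_\pm,\ul\phi,\bp\ul\phi,\ul{\dot g})$. It vanishes at zero, together with its derivatives in the first three arguments. Separating the terms in which all the derivatives fall on one of these arguments, and using \eqref{low} for the terms of lower order, we get
\[
 \Bigl(\sum_{|I|\leq m-2}|\bp^IG|_2^2\Bigr)^{1/2}\leq C\delta\,\mathcal S_m(\ul Y)+C_m\bigl(\gamma^{-1}\mathcal S_m(\ul Y)+|\ul{\dot g}|_m\bigr)\leq\bigl(C\delta+C_m\gamma^{-1/4}\bigr)\mathcal A ,
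\]
where $C$ does not depend on~$m$. For $|I|\leq m-2$, the commutators satisfy
\[
 \Vert[L,\bp^I]\dot U\Vert_2\leq C_m\bigl(\NN_m(Y)+\mathcal A\bigr),\qquad
 |[\BB_*,\bp^I](\dot U,\phi)|_2\leq C_m\gamma^{-1}\NN_m(Y).
\]
Applying Theorem~\ref{T02} to $\bp^I(\dot U,\phi)$ and summing, we obtain
\begin{equation}
 \gamma\sum_{|I|\leq m-2}\Vert\bp^I\dot U\Vert_2^2+\mathcal S_m(Y)^2\leq\bigl(C\delta^2+C_m\gamma^{-1/2}\bigr)\mathcal A^2+C_m\gamma^{-1}\NN_m(Y)^2 ,
 \label{Uest}
\end{equation}
again with $C$ independent of $m$. Recovering the normal derivatives from \eqref{I2} then gives
$\Vert\dot U\Vert_m^2\leq C_m\gamma^{-1}(\mathcal A^2+\NN_m(Y)^2)$.
We add this to \eqref{gest} and \eqref{Uest}. The inequality \eqref{final} follows by fixing $\delta$ with $C\delta^2\leq1/16$ and then taking $\gamma$ large.
\end{proof}

\begin{Theorem}
\label{T03}
If $T$ is sufficiently small, then \eqref{S1}--\eqref{S3} has an admissible solution. For every $m\geq10$, it satisfies $\NN_m(Y)\leq\RR_m$ with a sufficiently large~$\gamma$.
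\end{Theorem}

\begin{proof}
We iterate starting with $Y^{(0)}=0$. First let $m=10$, $M=1$, and $\gamma=\gamma_{10}$. Admissible functions extend by zero to negative times. Thus, if $\gamma T\leq1$, the Sobolev inequality gives $\Vert Z\Vert_{C^5}\leq C_S\NN_{10}(Y)$ with $C_S$ independent of $T$. We fix $T\leq1/\gamma$ so small that $C_S\RR_{10}\leq\delta$. Assume that $\NN_{10}(\ul Y)\leq\RR_{10}$. On any interval $[0,T']$ where $\Vert Z\Vert_{C^5}\leq1$, Lemma~\ref{L08} gives $\NN_{10}(Y)\leq\RR_{10}$, and hence $\Vert Z\Vert_{C^5}\leq\delta$. By continuity in $T'$, this holds on $[0,T]$. Therefore all the iterates are defined and satisfy $\NN_{10}\leq\RR_{10}$.

Let $m\geq11$, and suppose that the iterates are bounded in $\NN_{m-1}$. Then the functions $Z^{(i)}$ are bounded in $C^{m-4}$, and $m-4\geq\lfloor(m+1)/2\rfloor$. Thus Lemma~\ref{L08} applies to all the iterates with the same $\gamma_m$ and gives $\NN_m(Y^{(i)})\leq\RR_m$. The time $T$ does not depend on~$m$.

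Next, we subtract two consecutive steps of the iteration. Because of the uniform bounds just obtained, the sources in the differences of \eqref{Psys} and \eqref{I2} are bounded in $\Vert\cdot\Vert_2$ by $C\Vert Z^{(i)}-Z^{(i-1)}\Vert_2$. The difference of the functions $G$ is bounded in $|\cdot|_2$ by
$C\delta\,\mathcal S_2(Y^{(i)}-Y^{(i-1)})+C|g^{(i)}-g^{(i-1)}|_2$.
Theorem~\ref{T02} and the proof of \eqref{gest} with $m=2$ yield
\[
 \NN_2(Y^{(i+1)}-Y^{(i)})\leq C\bigl(\delta+\gamma^{-1/4}\bigr)\NN_2(Y^{(i)}-Y^{(i-1)}),
\]
where $C$ depends on the iterates only through the bound $\Vert Z^{(i)}\Vert_{C^5}\leq1$. We may assume that $\delta$ was chosen with $C\delta\leq1/4$. For large $\gamma$, the sequence is then Cauchy in $\NN_2$. By interpolation, it converges in $C^\infty$ on each side, and the limit is a fixed point.
\end{proof}

\section{Existence and uniqueness of the development}

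\begin{proof}[Proof of Theorem~\ref{T01}]
Away from $S$, we use the classical theorem for \eqref{EE}: smooth data with $w>0$ and $0<c<1$ which satisfy the constraints have a smooth development, unique near the initial hypersurface up to an isometry~\cite{CB,L}. An isometry which fixes an open part of $\Sigma\setminus S$ is determined near it by the normal exponential map. Hence developments and isometries obtained near $S$ and near $\Sigma\setminus S$ agree on the overlap after shrinking the neighborhoods, and it suffices to argue near~$S$.

(i) Let $Y$ be given by Theorem~\ref{T03}. For $|r|\leq r_0/4$, the pair $(g,U)$ solves the reduced system in the coordinates $y=\eta$, and \eqref{RH} holds on the front. Since $Y$ is flat and the coordinates $y_*$ are harmonic for $g_*$, the field $H$ is flat. By Lemma~\ref{L01}, it is a $C^1$ solution of a homogeneous wave equation with bounded lower order coefficients. Its energy identity has no term on $\Gamma$, and thus $H=0$ for $|r|\leq r_0/4-C_*t$. Therefore \eqref{EE} holds there. Pulling back by the $C^2$ map $\eta$, we get a piecewise smooth solution with a $C^1$ metric. It has the Taylor series of the formal development at $t=0$, so it induces the given data. The conditions \eqref{Lax} and \eqref{stab} persist for a short time by continuity.

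(ii) Let $(g,U)$ and $(g',U')$ be two developments. By Lemma~\ref{L02}, we may assume that their difference is flat. By Lemma~\ref{L05}, they have harmonic coordinates $y$ and $y'$ with $y'-y$ flat. We choose $r_0$ so that these are defined for $|r|\leq3r_0$. We use the first development as the formal development in Section~\ref{sec5}, with $y_*=y$. Then $R_1=R_2=0$.

The smooth hypersurfaces $y(\Gamma)$ and $y'(\Gamma)$ have contact of infinite order along $y(S)$. By the implicit function theorem, the second one is parametrized by $y+\phi N_*$ with a smooth flat $\phi$. Let $\eta$ be the corresponding ALE map. For small $T$, the map $(y')^{-1}\circ\eta$ is a piecewise smooth $C^2$ diffeomorphism defined for $|r|\leq2r_0$. It preserves $\Gamma$ and differs from the identity by a flat term. Composing the $y'$ components of $(g',U')$ with it, we obtain a solution of \eqref{S1}--\eqref{S3} for which $Y$ is flat.

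For $r_0/2\leq|r|\leq2r_0$, we have $\eta=y$. There both solutions are smooth and satisfy the same reduced system with the same Cauchy data. By the domain of dependence property, $\dot W$ vanishes in $\Omega\setminus\CC$. Thus $Y$ is an admissible fixed point of \eqref{I1}--\eqref{I3}. Since it is flat, $\Vert Z\Vert_{C^5}\leq\delta$ for small $T$. Lemma~\ref{L08} with $\ul Y=Y$ and $\RR_{10}=0$ gives $\NN_{10}(Y)\leq\frac12\NN_{10}(Y)$, so that $Y=0$. Hence $(y')^{-1}\circ y$ is the required isometry.
\end{proof}

\end{document}
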